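# The zero-diffusion limit and global weak solutions for FENE bead-spring chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes–Fokker–Planck system for finitely extensible (FENE) bead-spring chains in two and three dimensions, with the full, non-corotational drag. We prove that, as the centre-of-mass diffusion tends to zero, arbitrary weak solutions of bounded energy converge strongly, along a subsequence, to a weak solution of the model without diffusion. This answers a question of Masmoudi. It also gives global weak solutions of the non-diffusive model for any number of springs and all data of finite free energy. In two dimensions there is no anomalous dissipation in the limit.

## 1. The model and the results

### 1.1 The model

We work in the setting of Barrett and Süli [2]. Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain and let $Q=(0,T)\times\Omega$. A chain with $K\ge1$ springs has configuration $q=(q_1,\dots,q_K)\in D=D_1\times\dots\times D_K$, where each $D_i\subset\mathbb R^d$ is an open ball centred at $0$. Put $\delta_i=\operatorname{dist}(q_i,\partial D_i)$ and $\delta=\min_i\delta_i$.

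The potential is $U(q)=\sum_iU_i(|q_i|^2/2)$, where $U_i\in C^2$, $U_i(0)=0$, and
$$e^{-U_i}\asymp\delta_i^{\gamma_i},\qquad U_i'\asymp\delta_i^{-1},\qquad\gamma_i>1.\tag{1}$$
This includes the classical FENE potential $U_i(s)=-\frac b2\log(1-2s/b)$ with $b>2$. Let $M=ce^{-U}$ be normalized so that $d\mu=M\,dq$ is a probability measure. Let $A$ be the symmetric positive definite $Kd\times Kd$ matrix obtained by tensoring the Rouse matrix with the identity and dividing by twice the Weissenberg number. For a $d\times d$ matrix $G$ write $Gq=(Gq_1,\dots,Gq_K)$.

The unknowns are the velocity $u$ and the configuration density $Mf$. Given $\nu,k>0$, $\varepsilon\ge0$ and $F\in L^2(0,T;H^{-1})$, the system is
$$\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u+\nabla p=k\operatorname{div}\tau(f)+F,\qquad\operatorname{div}u=0,\tag{2}$$
$$M(\partial_tf+u\cdot\nabla_xf-\varepsilon\Delta_xf)=\operatorname{div}_q\big(M(A\nabla_qf-(\nabla u)q\,f)\big),\tag{3}$$
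with no-slip conditions for $u$ and no-flux conditions for $f$. The isotropic part of the Kramers stress is absorbed in the pressure, so that
$$\tau(f)=\sum_i\int_D\nabla_{q_i}U\otimes q_i\,f\,d\mu,\qquad G:\tau(f)=\int_DGq\cdot\nabla U\,f\,d\mu .$$
Define
$$H(f)=\int_D(f\log f-f+1)\,d\mu,\qquad I(f)=4\int_DA\nabla_q\sqrt f\cdot\nabla_q\sqrt f\,d\mu,$$
$$I_x(f)=4\int_D|\nabla_x\sqrt f|^2\,d\mu,\qquad J(f)=1+I(f).$$
We set $I(f)=\infty$ unless $\sqrt f\in H^1_{\rm loc}(D)$.

A *density* is a function $f\ge0$ on $D$ with $\int f\,d\mu=1$. Data $(u_0,f_0)$ are *admissible* if $u_0\in L^2_\sigma(\Omega)$, $f_0(x,\cdot)$ is a density for a.e. $x$, and $\int_\Omega H(f_0)\,dx<\infty$.

**Definition.** A *weak solution* is a pair $(u,f)$ with the following properties.

* The field $u\in L^2(0,T;H_0^1)$ is divergence-free, $f(t,x,\cdot)$ is a density for a.e. $(t,x)$, and
$$\mathcal E_\varepsilon(u,f):=\operatorname*{ess\,sup}_{t<T}\int_\Omega\big(|u|^2+H(f)\big)+\int_Q\big(|\nabla u|^2+I(f)+\varepsilon I_x(f)\big)<\infty .$$
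* Equation (2) holds, with datum $u_0$, against divergence-free fields in $C_c^\infty([0,T)\times\Omega)$.
* With $G=\nabla u$, for all $\phi\in C_c^\infty([0,T)\times\overline\Omega\times\overline D)$,
$$\int_Q\!\int_D\Big[f(\partial_t\phi+u\cdot\nabla_x\phi+Gq\cdot\nabla_q\phi)-\varepsilon\nabla_xf\cdot\nabla_x\phi-A\nabla_qf\cdot\nabla_q\phi\Big]d\mu+\int_\Omega\!\int_Df_0\,\phi(0)\,d\mu=0.\tag{4}$$

When $\varepsilon=0$, the terms containing $\varepsilon$ are omitted.

### 1.2 Previous results

**Theorem A** (Barrett–Süli [2, Theorem 6.1]). *For $0<\varepsilon\le1$ and admissible data there is a weak solution with*
$$\mathcal E_\varepsilon(u,f)\le C\Big(\|u_0\|_{L^2}^2+\int_\Omega H(f_0)+\|F\|^2_{L^2H^{-1}}\Big),$$
*where $C$ is independent of $\varepsilon$ and $T$.*

The proof takes its compactness in $x$ from the term $\varepsilon I_x$. Physically $\varepsilon$ is very small, and the standard model has $\varepsilon=0$. In that case the energy bound gives only weak convergence of each factor in the drag term $(\nabla u)q\,f$.

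For $\varepsilon=0$, Lions and Masmoudi [7] treated corotational dumbbells. Masmoudi [8] then proved existence for the full FENE dumbbell model, $K=1$, under the additional hypothesis
$$\int_\Omega\Big(\int_Df_0\log^2f_0\,d\mu\Big)^{1/2}dx<\infty .$$
He asked whether this hypothesis can be removed. In his concluding section he also asked whether solutions with $\varepsilon>0$ converge to a solution with $\varepsilon=0$. A paper on that question was announced there, but Dębiec and Süli [3, §1] record that convergence is not known "in any sense". Peng [9] has recently given existence results for FENE fluids with internal states, at positive and at zero diffusivity. For chains with $K\ge2$, all large-data existence results known to me require $\varepsilon>0$ or another regularization.

### 1.3 New results

**Theorem 1 (zero-diffusion limit).** *Let $0<\varepsilon_n\to0$. Let $(u_n,f_n)$ be any weak solutions with $\varepsilon=\varepsilon_n$, force $F$ and admissible data $(u_{0,n},f_{0,n})$, such that $\sup_n\mathcal E_{\varepsilon_n}(u_n,f_n)<\infty$. Suppose that $u_{0,n}\rightharpoonup u_0$ in $L^2$ and $f_{0,n}\to f_0$ in $L^1(dx\,d\mu)$, with $(u_0,f_0)$ admissible.*

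*Then there is a weak solution $(u,f)$ with $\varepsilon=0$ and data $(u_0,f_0)$ such that, along a subsequence and for every $1\le p<2$,*
$$u_n\to u\ \text{ in }L^2(Q),\qquad f_n\to f\ \text{ in }L^1(dt\,dx\,d\mu),$$
$$\nabla u_n\to\nabla u\quad\text{and}\quad\tau(f_n)\to\tau(f)\quad\text{in }L^p(Q).$$
*Moreover $\mathcal E_0(u,f)\le\liminf\mathcal E_{\varepsilon_n}(u_n,f_n)$ along this subsequence.*

**Theorem 2 (existence without diffusion).** *For every $K\ge1$, all admissible data and every $F\in L^2(0,\infty;H^{-1})$, the system with $\varepsilon=0$ has a weak solution on $(0,\infty)$. It satisfies the bound of Theorem A.*

Let $X(t,a)$ denote the DiPerna–Lions flow of $u$, recalled in §2.3.

**Theorem 3 (structure of the limit).** *Let $(u,f)$ be a limit as in Theorem 1.*

(a) *For a.e. $a\in\Omega$, the function $t\mapsto f(t,X(t,a),\cdot)$ solves the spatially homogeneous Fokker–Planck equation with velocity gradient $\nabla u(t,X(t,a))$ and datum $f_0(a,\cdot)$. For a.e. $t$,*
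$$\int_\Omega H(f(t))+\int_0^t\!\!\int_\Omega I(f)=\int_\Omega H(f_0)+\int_0^t\!\!\int_\Omega\nabla u:\tau(f).\tag{5}$$

(b) *Suppose in addition that $d=2$, that $u_{0,n}\to u_0$ in $L^2$, and that $\int H(f_{0,n})\to\int H(f_0)$. Then $(u,f)$ satisfies the free-energy equality, and for every $t<T$,*
$$\nabla u_n\to\nabla u\ \text{ in }L^2((0,t)\times\Omega),\qquad\varepsilon_n\int_0^t\!\!\int_\Omega I_x(f_n)\to0 .$$

These results cover all the potentials treated in [2]. They do not cover Hookean springs. For $K=1$, the existence theorem of [8] also allows $0<b\le2$, non-constant polymer density and the whole space, which are not treated here.

### 1.4 Idea of the proof

We show that the Young measure of $(\nabla u_n,f_n)$ is a Dirac mass. As in [7, 8], the momentum equation controls oscillations of $\nabla u_n$ by those of the stress, and defects are transported using DiPerna–Lions theory.

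Along each trajectory we compare $f_n$ with a spatially homogeneous solution $g$, using a convex squared distance $h(f_n,g)$. The stress difference produces an error $h\,J(f_n)$, and $J(f_n)$ is only bounded in $L^1$. The dissipation of the product $h\,H(f_n)$ has the right form to absorb this error. However, that product is not convex, so the diffusion in $x$ would create terms of the wrong sign.

The main new ingredient is a *convex* function $Z$ of $(H,h)$ with $\partial_HZ\gtrsim h-e^{-\ell}$. It absorbs the error up to $O(e^{-\ell})$, at the price of a Gronwall rate $O(\ell)$. As in Yudovich's uniqueness argument [11], this logarithmic loss is affordable.

## 2. Preliminaries

### 2.1 Inequalities in configuration space

Let $\|f\|_*=\int_D|f|\delta^{-1}d\mu$. Let $\mathcal P$ be the Polish space of densities with $\|f\|_*<\infty$, metrized by this norm. Since $|\nabla U|\le C/\delta$, we have $|\tau(f)|\le C\|f\|_*$, so $\tau$ is continuous on $\mathcal P$.

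For densities $f,g$ we use the Le Cam divergence
$$h(f,g)=\int_D\frac{(f-g)^2}{f+g}\,d\mu,\qquad\tfrac12\|f-g\|_{L^1(\mu)}^2\le h(f,g)\le\|f-g\|_{L^1(\mu)}\le2.\tag{6}$$
The integrand has bounded partial derivatives, so $h$ is Lipschitz for the $L^1(\mu)$ norm.

**Lemma 1.** *The sets $\{J\le m\}$ are compact in $\mathcal P$. For densities with $J(f),J(g)<\infty$,*
$$\int_D\frac f{\delta^2}\,d\mu+\int_D\frac{|\nabla(Mf)|^2}{Mf}\,dq\le CJ(f),\tag{7}$$
$$|\tau(f)|^2+\|f\|_*^2\le CJ(f),\qquad|\tau(f)-\tau(g)|^2\le C\,h(f,g)\,\big(J(f)+J(g)\big).\tag{8}$$

*Proof.* For $\gamma>1$ and $v(1)=0$, Hardy's inequality states that
$$\int_0^1s^{\gamma-2}v^2\,ds\le\frac4{(\gamma-1)^2}\int_0^1s^\gamma|v'|^2\,ds .$$
Apply it along the radii of each $D_i$, to $\sqrt f$ times a cut-off vanishing near the centre. By (1), this bounds the first term in (7). The bound on the second follows from $\nabla(Mf)=M(\nabla f-f\nabla U)$.

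The Cauchy–Schwarz inequality gives $\|f\|_*^2\le\int f\delta^{-2}d\mu$ and $\|f-g\|_*^2\le h(f,g)\int(f+g)\delta^{-2}d\mu$. This proves (8).

On $\{J\le m\}$, the function $\sqrt f$ is bounded in $H^1_{\rm loc}(D)$, and $\int_{\delta<\rho}f\delta^{-1}d\mu\le Cm\rho$. Compactness follows from Rellich's theorem and the lower semicontinuity of $I$. ∎

Fix cut-offs $\chi_\rho\in C_c^\infty(D;[0,1])$ with $\chi_\rho=1$ on $\{\delta\ge\rho\}$ and $|\nabla\chi_\rho|\le C\delta^{-1}\mathbf 1_{\{\delta<\rho\}}$. Integrating by parts with these cut-offs shows that $G:\tau(1)=0$ for trace-free $G$.

### 2.2 Young measures

We use the following standard facts [1]. Let $Y$ be a Polish space and let $y_n:Q\to Y$ be measurable. Suppose that $\sup_n\int_Q\Phi(y_n)<\infty$ for some $\Phi\ge0$ with compact sublevel sets. Then a subsequence generates a measurable family of probability measures $\pi_{t,x}$ on $Y$. Writing $\langle j\rangle(t,x)=\int j(t,x,y)\,d\pi_{t,x}(y)$, we have
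$$\int_Q\langle j\rangle\le\liminf_n\int_Qj(t,x,y_n)\tag{9}$$
whenever $j$ is jointly measurable, lower semicontinuous in $y$, and the negative parts of $j(\cdot,y_n)$ are equi-integrable.

In particular, $j(\cdot,y_n)\rightharpoonup\langle j\rangle$ in $L^1$ if $j$ is continuous in $y$ and this sequence is equi-integrable. If $\pi_{t,x}$ is a Dirac mass a.e., then $y_n$ converges in measure. Two $\mathbb R^m$-valued sequences whose difference tends to zero in measure generate the same Young measure.

### 2.3 The flow

Let $u\in L^2(0,T;H_0^1(\Omega))$ be divergence-free, extended by zero to $\mathbb R^d$. By DiPerna and Lions [4] there is a flow $X$ with two properties. For a.e. $a$, the curve $X(\cdot,a)$ is an absolutely continuous solution of $\dot X=u(t,X)$ with $X(0,a)=a$. Each map $X(t,\cdot)$ preserves Lebesgue measure.

The flow fixes the exterior of $\Omega$, so $(t,a)\mapsto(t,X(t,a))$ preserves Lebesgue measure on $Q$.

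**Lemma 2.** *Let $v\in L^\infty(Q)$, $v_0\in L^\infty(\Omega)$ and $S\in L^1(Q)$ satisfy*
$$-\int_Qv(\partial_t\phi+u\cdot\nabla\phi)\le\int_\Omega v_0\phi(0)+\int_QS\phi\qquad\text{for all }0\le\phi\in C_c^\infty([0,T)\times\Omega).$$
*Then $v(t,X(t,a))\le v_0(a)+\int_0^tS(s,X(s,a))\,ds$ for a.e. $(t,a)\in Q$.*

*Proof.* Extend all functions by zero outside $\Omega$. Hardy's inequality in $H_0^1$ gives $u/\operatorname{dist}(x,\partial\Omega)\in L^2(Q)$. Cutting off near $\partial\Omega$ therefore extends the hypothesis to test functions on $[0,T)\times\mathbb R^d$.

For $t<0$ put $v=v_0$, $u=0$, $S=0$ and $X(t,a)=a$. Then $\partial_tv+\operatorname{div}(uv)\le S$ in distributions on $(-1,T)\times\mathbb R^d$.

Mollify in $x$, use the commutator lemma [4, Lemma II.1], and then mollify in $t$ on a smaller scale. This gives smooth functions $v_j$ with $\partial_tv_j+u\cdot\nabla v_j\le S_j$, where $v_j\to v$ and $S_j\to S$ in $L^1_{\rm loc}$. Compose with the flow and pass to the limit, using preservation of measure. We obtain $\partial_t[v(t,X(t,a))]\le S(t,X(t,a))$ in distributions on $(-1,T)\times\Omega$. The claim follows. ∎

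## 3. Fokker–Planck estimates

In this section fix $\varepsilon>0$ and a divergence-free $u\in L^2(0,T;H_0^1)$. Let $G\in L^2(Q)$ be a trace-free matrix field. We call $f$ a *solution with drift $G$* if $f$ and its datum $f_0$ take values in densities, $\int_Q(I(f)+I_x(f))<\infty$, and (4) holds.

Write $\mathcal L=\partial_t+u\cdot\nabla_x-\varepsilon\Delta_x$. For $\eta\in L^\infty(Q)\cap L^2(0,T;H^1)$ and $S\in L^1(Q)$, the statement "$\mathcal L\eta=S$ with datum $\eta_0$" means that
$$\int_Q\big[-\eta(\partial_t\phi+u\cdot\nabla\phi)+\varepsilon\nabla\eta\cdot\nabla\phi\big]=\int_\Omega\eta_0\phi(0)+\int_QS\phi$$
for all $\phi\in C_c^\infty([0,T)\times\overline\Omega)$.

### 3.1 A chain rule

**Lemma 3.** *Let $f,g$ be solutions with drifts $G,B$, and put $z=(z_1,z_2)=(f,g)$. Let $\Psi\in C^2([0,\infty)^2)$ have derivatives satisfying*
$$|\Psi_j|\le C,\qquad|\Psi_{jl}|\le C(1+z_j)^{-1/2}(1+z_l)^{-1/2}.$$
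*Then $\eta=\int_D\Psi(z)\,d\mu$ satisfies, with datum $\int_D\Psi(f_0,g_0)\,d\mu$,*
$$\begin{aligned}\mathcal L\eta={}&-\sum_{j,l}\int_D\Psi_{jl}(z)\big(\varepsilon\nabla_xz_j\cdot\nabla_xz_l+A\nabla_qz_j\cdot\nabla_qz_l\big)d\mu\\&+G:\tau\big(z\cdot D\Psi(z)-\Psi(z)\big)+\int_D\Psi_2(z)\,(G-B)q\cdot\nabla_q(Mg)\,dq .\end{aligned}\tag{10}$$

*Proof.* The function $\eta$ is bounded, and $|\nabla\eta|^2\le C(I_x(f)+I_x(g))$. The right side of (10) lies in $L^1(Q)$ by Lemma 1.

Put $G_1=G$ and $G_2=B$. Dividing test functions by $M$ shows that, locally in $q$,
$$\mathcal Lz_j=\operatorname{div}_q(A\nabla_qz_j)+r_j,\qquad r_j=-A\nabla U\cdot\nabla_qz_j-M^{-1}G_jq\cdot\nabla_q(Mz_j).$$
Here $r_j\in L^1(Q\times D')$ for every $D'\Subset D$.

Let a superscript $\sigma$ denote mollification in $q$. Fix $q\in\operatorname{supp}\chi_\rho$ and a small $\sigma$. Since $z_j$ has mass one, $z_j^\sigma(\cdot,\cdot,q)\in L^\infty(Q)\cap L^2(0,T;H^1)$. The mollified right side is bounded by $C_{\sigma,\rho}(1+|G_j|+I(z_j)^{1/2})$, which lies in $L^2(Q)$. To see this for the drift term, move the derivative onto the mollifier.

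Thus $\partial_tz_j^\sigma\in L^2(0,T;(H^1)')$, and the usual chain rule in this class gives
$$\mathcal L\Psi(z^\sigma)=\sum_j\Psi_j(z^\sigma)\big(\operatorname{div}_q(A\nabla_qz_j^\sigma)+r_j^\sigma\big)-\varepsilon\sum_{j,l}\Psi_{jl}(z^\sigma)\nabla_xz_j^\sigma\cdot\nabla_xz_l^\sigma .$$

Integrate against $\chi_\rho M\,dq$, integrate the $\operatorname{div}_q$ term by parts, and let $\sigma\to0$. The functions $z^\sigma$, $\nabla_{x,q}z^\sigma$ and $r^\sigma$ converge a.e. and in $L^1(Q\times\operatorname{supp}\chi_\rho)$. By Cauchy–Schwarz, the quadratic terms are dominated by
$$C\sum_j\big(|\nabla_{x,q}\sqrt{z_j}|^2\big)^\sigma,$$
which converges in $L^1$. Hence every term converges.

The term in which the derivative falls on $M$ cancels the contribution of the first part of $r_j$. The drift terms satisfy the identity
$$-\sum_j\Psi_j\,G_jq\cdot\nabla_q(Mz_j)=-Gq\cdot\nabla_q(M\Psi)+(z\cdot D\Psi-\Psi)\,M\,Gq\cdot\nabla U+\Psi_2\,(G-B)q\cdot\nabla_q(Mg).$$
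Since $\operatorname{div}_q(Gq)=0$, we obtain (10) with a factor $\chi_\rho$ in each integral, plus the error
$$\int_D\big(\Psi(z)\,Gq-A\nabla_q\Psi(z)\big)\cdot\nabla\chi_\rho\,d\mu .$$
This error is bounded by $C\int_{\delta<\rho}\big(|G|(1+|z|)+|\nabla_qz|\big)\delta^{-1}d\mu$. By (7), the integrand is integrable over $Q\times D$. So the error tends to zero in $L^1(Q)$ as $\rho\to0$. ∎

### 3.2 Truncated entropies

For $R\in\mathbb N$ choose $\xi_R\in C_c((0,\infty))$ with $0\le\xi_R\uparrow1$. Define $\beta_R$ by $\beta_R''(s)=\xi_R(s)/s$ and $\beta_R(1)=\beta_R'(1)=0$. Then
$$b_R(s):=s\beta_R'(s)-\beta_R(s)=\int_1^s\xi_R .$$
Let $c_R$ be a primitive of $\sqrt{\beta_R''}$, and put
$$H_R(f)=\int\beta_R(f)\,d\mu,\qquad I_R(f)=\int A\nabla c_R(f)\cdot\nabla c_R(f)\,d\mu,\qquad\tau_R(f)=\tau(b_R(f)).$$
Here $I_R(f)=\infty$ unless $c_R(f)\in H^1_{\rm loc}(D)$.

On densities, $H_R$ and $\tau_R$ are bounded and continuous for the $L^1(\mu)$ norm, and $I_R$ is lower semicontinuous. If $J(f)<\infty$ and $G$ is trace-free, then as $R\to\infty$,
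$$0\le H_R(f)\uparrow H(f),\qquad I_R(f)\uparrow I(f),\qquad G:\tau_R(f)\to G:\tau(f),\qquad|\tau_R(f)|^2\le CJ(f).\tag{11}$$
The last two statements follow from $|b_R(s)|\le|s-1|$, $b_R(s)\to s-1$ and $G:\tau(1)=0$.

For a solution with drift $G$, Lemma 3 gives
$$\mathcal LH_R(f)=G:\tau_R(f)-I_R(f)-\varepsilon\int_D\beta_R''(f)|\nabla_xf|^2d\mu\ \le\ G:\tau_R(f)-I_R(f).\tag{12}$$
Suppose $\int_\Omega H(f_0)<\infty$. Test the equality in (12) with functions of $t$ alone and let $R\to\infty$. For a.e. $t$ we get
$$\int_\Omega H(f(t))+\int_0^t\!\!\int_\Omega\big(I(f)+\varepsilon I_x(f)\big)=\int_\Omega H(f_0)+\int_0^t\!\!\int_\Omega G:\tau(f).\tag{13}$$

### 3.3 The distance between two solutions

For $\kappa>0$, the function $\Psi(f,g)=(f-g)^2/(f+g+\kappa)$ is convex and satisfies the hypotheses of Lemma 3. With $w=(f-g)/(f+g+\kappa)\in[-1,1]$, one computes
$$z\cdot D\Psi-\Psi=\kappa w^2,\qquad\Psi_2=-2w-w^2.$$
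In particular $\int\Psi_2^2\,g\,d\mu\le9h(f,g)$.

Let $h^\kappa=\int\Psi\,d\mu$, which increases to $h$ as $\kappa\downarrow0$. Apply (10), the Cauchy–Schwarz inequality and (7). We find that the $L^1$ function $\mathcal Lh^\kappa(f,g)$ satisfies
$$\mathcal Lh^\kappa(f,g)\le C_0\,|G-B|\,\big(J(g)\,h(f,g)\big)^{1/2}+C\kappa|G|.\tag{14}$$
The constant $C_0$ depends only on $D$, $U$ and $A$.

### 3.4 Homogeneous comparison solutions

**Lemma 4.** *Let $B\in L^\infty(0,T)$ be trace-free and let $g_0\in L^2(\mu)$ be a density. There is a density-valued $g\in C([0,T];L^2(\mu))$ with $g(0)=g_0$ such that*
$$\frac d{dt}\int_Dg\phi\,d\mu=\int_D(Bq\,g-A\nabla g)\cdot\nabla\phi\,d\mu\qquad\text{for all }\phi\in C^\infty(\overline D),\tag{15}$$
$$\int_0^TI(g)\,dt\le2H(g_0)+C\int_0^T|B|^2dt.\tag{16}$$

*Proof.* Let $H^1_\mu$ be the Hilbert space of $v\in H^1_{\rm loc}(D)$ with $v,\nabla v\in L^2(\mu)$. Since $Bq$ is bounded, the form $\int(A\nabla g-Bq\,g)\cdot\nabla\phi\,d\mu$ is bounded on $H^1_\mu$ and satisfies Gårding's inequality. J.-L. Lions' theorem gives a solution in $L^2(0,T;H^1_\mu)\cap H^1(0,T;(H_\mu^1)')$.

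Testing with $1$ and with $\min(g,0)$ shows that $g(t)$ is a density. Testing with $\log(g+\alpha)$, where $\alpha>0$, and using Young's inequality gives
$$\frac d{dt}H(g+\alpha)+\frac12\int_D\frac{A\nabla g\cdot\nabla g}{g+\alpha}\,d\mu\le C|B|^2 .$$
Integrate in time and let $\alpha\to0$. ∎

Regarded as a function independent of $x$, such a $g$ is a solution with drift $B$ for *every* $u$ and $\varepsilon$.

Choose a countable set of bounded trace-free $B$ that is dense among the trace-free elements of $L^2(0,T)$. Choose also a countable set of densities $g_0$ that is $L^2(\mu)$-dense among the square-integrable densities. Let $\mathcal G$ be the product of these two sets.

Given a trace-free $G^*\in L^2(0,T)$ and a density $f^*$ with $H(f^*)<\infty$, there are $(B_j,g_{0,j})\in\mathcal G$ whose solutions $g_j$ satisfy
$$B_j\to G^*\ \text{ in }L^2(0,T),\qquad g_{0,j}\to f^*\ \text{ in }L^1(\mu),\qquad\sup_j\int_0^TJ(g_j)\,dt<\infty.\tag{17}$$
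Indeed, the normalized truncations of $f^*$ converge to $f^*$ with bounded entropy, and $H$ is continuous on densities for the $L^2(\mu)$ norm. The last property in (17) then follows from (16).

## 4. Information from the momentum equation

We now take the sequence of Theorem 1 and pass to subsequences without relabelling.

By (8), $\tau_n=\tau(f_n)$ is bounded in $L^2(Q)$. The usual Aubin–Lions argument for the Navier–Stokes equations [10, Chapter III] gives $u_n\to u$ in $L^2(Q)$ and $u_n\rightharpoonup u$ in $L^2(0,T;H_0^1)$. Since $u_n$ is bounded in $L^{10/3}(Q)$, it also converges in $L^3(Q)$.

By Lemma 1, the function $|G|^2+J(f)$ has compact sublevel sets in $\{\text{trace-free matrices}\}\times\mathcal P$. Hence $(\nabla u_n,f_n)$ generates a Young measure $\pi_{t,x}$. In §§4–5, $(G,f)$ denotes its integration variable. By §2.2,
$$\langle|G|^2+J(f)+H(f)\rangle\in L^1(Q),\qquad\langle G\rangle=\nabla u,\qquad\tau_n\rightharpoonup\langle\tau\rangle\ \text{ in }L^2(Q).\tag{18}$$
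Put $\nu_0=\nu/k$.

**Proposition 5.** *Almost everywhere in $Q$,*
$$\big\langle\nu_0|G-\nabla u|^2+(G-\nabla u):\tau(f)\big\rangle\le0.\tag{19}$$

*Proof.* Let $\mathcal H=\partial_t-\nu\Delta+1$ on $\mathbb R^{1+d}$. Let $\mathbb P$ be the Leray projector on $\mathbb R^d$, and put $\mathcal T=\nabla\mathcal H^{-1}\mathbb P\operatorname{div}$. The operator $\mathcal T$ is bounded on $L^p(\mathbb R^{1+d})$ for $1<p<\infty$. This follows from the $L^p$ estimate for the heat equation [6, Chapter IV] and the boundedness of $\mathbb P$. Plancherel's theorem gives
$$\int_{\mathbb R^{1+d}}\big(\nu|\mathcal T\Xi|^2+\Xi:\mathcal T\Xi\big)=-\|\mathcal H^{-1}\mathbb P\operatorname{div}\Xi\|_{L^2}^2\le0\qquad\text{for }\Xi\in L^2.\tag{20}$$

*Localization.* Put
$$v_n=u_n-u,\qquad\omega_n=\operatorname{curl}v_n:=\nabla v_n-(\nabla v_n)^{\mathsf T},\qquad S_n=k(\tau_n-\langle\tau\rangle)-(u_n\otimes u_n-u\otimes u).$$
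Both $\omega_n$ and $S_n$ tend weakly to zero in $L^{3/2}(Q)$. Subtracting from (2) its weak limit gives
$$(\partial_t-\nu\Delta)\omega_n=\operatorname{curl}\operatorname{div}S_n\quad\text{in }\mathcal D'(Q).$$
For $\chi\in C_c^\infty(Q)$ it follows that
$$\mathcal H(\chi\omega_n)=\operatorname{curl}\operatorname{div}(\chi S_n)+r_n^0+\sum_{j=1}^d\partial_jr_n^j .$$
Each $r_n^j$ is a linear combination of components of $S_n$ and $\omega_n$, with fixed coefficients in $C_c^\infty(Q)$.

The operators $\mathcal H^{-1}$ and $\partial_j\mathcal H^{-1}$ are convolutions with $L^1$ kernels. They therefore map weakly null sequences in $L^{3/2}$ with a common compact support to strongly null sequences.

Let $w_n=\mathcal H^{-1}\mathbb P\operatorname{div}(\chi S_n)$. Since also $v_n\to0$ strongly, both $\operatorname{curl}(\chi v_n-w_n)$ and $\operatorname{div}(\chi v_n-w_n)=v_n\cdot\nabla\chi$ tend to zero in $L^{3/2}$. The Calderón–Zygmund inequality now yields
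$$\chi\nabla v_n-\mathcal T(\chi S_n)\to0\quad\text{in }L^{3/2}(\mathbb R^{1+d}).\tag{21}$$

*Removal of concentrations.* The subsequence splitting lemma [5] states that a bounded sequence in $L^1(Q)$ has a subsequence that becomes equi-integrable once its terms are set to zero on suitable sets $E_n$ with $|E_n|\to0$. So we may assume that
$$\Xi_n=k\chi(\tau_n-\langle\tau\rangle)\mathbf 1_{Q\setminus E_n}$$
has $|\Xi_n|^2$ equi-integrable. By Hölder's inequality, $\chi S_n-\Xi_n\to0$ in $L^{3/2}$. By (21), $\mathcal T\Xi_n-\chi\nabla v_n\to0$ in $L^{3/2}$.

Consequently $(\mathcal T\Xi_n,\Xi_n)$ generates on $Q$ the image of $\pi$ under the map
$$(G,f)\mapsto\big(\chi(G-\nabla u),\ k\chi(\tau(f)-\langle\tau\rangle)\big).$$
Since $\Xi_n=0$ outside $Q$, inequality (20) remains true when the integral is restricted to $Q$. Its integrand is at least $-|\Xi_n|^2/(4\nu)$, so (9) applies and gives
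$$\int_Q\chi^2\big\langle\nu|G-\nabla u|^2+k(\tau(f)-\langle\tau\rangle):(G-\nabla u)\big\rangle\le0 .$$
As $\chi$ is arbitrary and $\langle G-\nabla u\rangle=0$, (19) follows. ∎

## 5. The Young measure is a Dirac mass

**Proposition 6.** *For a.e. $a\in\Omega$ the following holds. If $g_j$ satisfies (17) with $G^*(t)=\nabla u(t,X(t,a))$ and $f^*=f_0(a,\cdot)$, then*
$$\operatorname*{ess\,sup}_{t<T}\ \big\langle h(f,g_j(t))\big\rangle(t,X(t,a))\longrightarrow0.\tag{22}$$
*Consequently $\pi_{t,x}$ is a Dirac mass for a.e. $(t,x)$.*

The proof occupies the rest of this section.

### Step 1. Three elementary inequalities

Let $G,B$ be trace-free matrices, and let $f,g$ be densities with finite $J$. Write $W=G-B$, $\tilde\tau=\tau(f)-\tau(g)$ and $h=h(f,g)$. Then
$$G:\tau(f)=W:\tilde\tau+W:\tau(g)+B:\tau(f).$$
By (8) and Young's inequality there are positive constants $C_1,C_2,C_3$, depending only on $D,U,A,\nu_0$, such that
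$$G:\tau(f)-I(f)\le W:\tilde\tau+\tfrac{\nu_0}3|W|^2-\tfrac12J(f)+C_1\big(J(g)+|B|^2\big),\tag{23}$$
$$|W:\tilde\tau|\le\tfrac{\nu_0}3|W|^2+C_2\,h\,\big(J(f)+J(g)\big),\tag{24}$$
$$C_0\lambda|W|\big(J(g)h\big)^{1/2}\le\tfrac{\nu_0}3|W|^2+C_3\lambda^2J(g)\,h\qquad\text{for all }\lambda\ge0.\tag{25}$$
Set $\Lambda=2C_2$ and $C_4=\frac12+\Lambda$.

### Step 2. The convex function

Fix a smooth convex function $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta'=1$ on $[1,\infty)$. Take $(B,g_0)\in\mathcal G$, with solution $g$, and an integer $m\ge1$. Define
$$\Gamma(t)=m+C_1\int_0^t\big(J(g)+|B|^2\big)ds,\qquad N=\Lambda\big(\Gamma(T)+1\big),$$
$$L=C_2+C_3(1+N)^2,\qquad\ell(t)=m\exp\Big(L\int_t^TJ(g)\,ds\Big).$$
Thus $\ell\ge m$ and $\ell'=-L\ell J(g)$. For $y\ge0$ and $0\le h\le2$, put
$$Z(t,y,h)=\ell(t)\,h+\int_{e^{-\ell(t)}}^1\zeta\Big(y-\Gamma(t)+\frac{Nh}s\Big)ds,\qquad\theta=\partial_yZ.\tag{26}$$

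The function $Z$ is smooth and convex in $(y,h)$. It depends on $t$ smoothly through the absolutely continuous functions $\Gamma$ and $\ell$. It satisfies
$$0\le\theta\le1,\qquad0\le\partial_hZ\le(1+N)\ell,\qquad Z\ge\ell h,\qquad\partial_tZ\le-\Gamma'\theta,\tag{27}$$
$$Z(0,y,h)\le(1+N)\ell(0)\,h\quad\text{if }y\le m,\tag{28}$$
$$\Lambda(1-\theta)h\le\theta+(1+2\Lambda)e^{-\ell}.\tag{29}$$

Properties (27) and (28) follow from $0\le\zeta'\le1$, $0\le\zeta(r)\le r_+$, $\int_{e^{-\ell}}^1ds/s=\ell$ and $\ell'\le0$.

To prove (29), note that the argument of $\zeta$ is at least $1$ when $s\le\Lambda h$. Hence
$$\theta\ge\min(1,\Lambda h)-e^{-\ell}.$$
If $\Lambda h\le1$, the left side of (29) is at most $\Lambda h\le\theta+e^{-\ell}$. If $\Lambda h>1$, then $1-\theta\le e^{-\ell}$, and the left side is at most $2\Lambda e^{-\ell}$.

Now define
$$\mathcal Z_R(t,f)=Z\big(t,H_R(f),h(f,g(t))\big),$$
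$$\Sigma_R(t,G,f)=\theta\,\big[G:\tau_R(f)-I_R(f)-\Gamma'\big]+C_0\,\partial_hZ\,|G-B|\,\big(J(g)\,h(f,g)\big)^{1/2}.$$
Here $\theta$ and $\partial_hZ$ are evaluated at $(t,H_R(f),h(f,g(t)))$, and $0\cdot\infty=0$. When $H(f)$ and $J(f)$ are finite, let $\mathcal Z$ and $\Sigma$ be the same expressions with $H,\tau,I$ in place of $H_R,\tau_R,I_R$.

We claim that
$$\Sigma\le W:\tilde\tau+\nu_0|W|^2+C_4e^{-\ell}J(f)-\ell'\mathcal Z.\tag{30}$$
Use (23) for the square bracket. Write $\theta\,W:\tilde\tau=W:\tilde\tau-(1-\theta)W:\tilde\tau$, and apply (24) to the last term. Finally apply (25) with $\lambda=\partial_hZ$. This gives
$$\Sigma\le W:\tilde\tau+\nu_0|W|^2+\tfrac12\big[\Lambda(1-\theta)h-\theta\big]J(f)+\big[C_2+C_3(\partial_hZ)^2\big]h\,J(g).$$
By (29), the third term is at most $C_4e^{-\ell}J(f)$. By (27), the fourth is at most $L\ell^2hJ(g)\le L\ell J(g)\mathcal Z=-\ell'\mathcal Z$. This proves (30).

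### Step 3. The limit $n\to\infty$

Let $\mathcal L_n=\partial_t+u_n\cdot\nabla-\varepsilon_n\Delta$ and $\eta=(H_R(f_n),h^\kappa(f_n,g))$. By Lemma 3, $\eta$ is bounded and
$$(\partial_t-\varepsilon_n\Delta)\eta=\mathcal L_n\eta-u_n\cdot\nabla\eta\in L^1(Q).$$
On compact subsets of $\Omega$, its mollification $\eta^\sigma$ in $x$ is therefore smooth in $x$ and absolutely continuous in $t$. Convexity of $Z$ and (27) give
$$(\partial_t-\varepsilon_n\Delta)Z(t,\eta^\sigma)\le-\Gamma'\,\theta(t,\eta^\sigma)+D_{(y,h)}Z(t,\eta^\sigma)\cdot\big(\mathcal L_n\eta-u_n\cdot\nabla\eta\big)^\sigma .$$

Let $\sigma\to0$, using that $D_{(y,h)}Z$ is bounded. Both of its components are nonnegative, so we may insert (12) and (14). Then let $\kappa\to0$ by dominated convergence. We obtain
$$\mathcal L_n\,\mathcal Z_R(t,f_n)\le\Sigma_R(t,\nabla u_n,f_n)\tag{31}$$
against test functions $0\le\phi\in C_c^\infty([0,T)\times\Omega)$, with datum $\mathcal Z_R(0,f_{0,n})$.

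We now let $n\to\infty$, with $(B,g_0)$, $m$ and $R$ fixed.

* The function $\mathcal Z_R$ is bounded, and continuous in $f$ for the $L^1(\mu)$ norm. Hence $\mathcal Z_R(t,f_n)\to\langle\mathcal Z_R\rangle$ weakly-$*$ in $L^\infty(Q)$, and the data converge in $L^1(\Omega)$.
* The transport term converges because $u_n\to u$ strongly. The diffusion term $\varepsilon_n\int\mathcal Z_R(t,f_n)\Delta\phi$ tends to zero.
* The function $\Sigma_R$ is upper semicontinuous in $(G,f)$, because $\theta\ge0$ is continuous and $I_R\ge0$ is lower semicontinuous.
* The positive part of $\Sigma_R(t,\nabla u_n,f_n)$ is at most a constant times $(1+|\nabla u_n|)J(g)^{1/2}$. This is equi-integrable, since $\nabla u_n$ is bounded in $L^2(Q)$ and $J(g)^{1/2}$ is a fixed $L^2$ function.

So (9) applies to $-\phi\Sigma_R$, and we conclude that
$$(\partial_t+u\cdot\nabla)\langle\mathcal Z_R\rangle\le\langle\Sigma_R\rangle,\qquad\text{with datum }\mathcal Z_R(0,f_0).$$
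By (11) and (27), there is a constant $C_*$ independent of $R$ such that
$$|\Sigma_R|\le C_*\big(|G|^2+J(f)+J(g)+|B|^2\big).\tag{32}$$
In particular $\langle\Sigma_R\rangle\in L^1(Q)$. Lemma 2 now gives, for a.e. $(t,a)$,
$$\langle\mathcal Z_R\rangle(t,X(t,a))\le\mathcal Z_R(0,f_0(a))+\int_0^t\langle\Sigma_R\rangle(s,X(s,a))\,ds.\tag{33}$$

### Step 4. Gronwall's inequality on one trajectory

There are only countably many choices of $(B,g_0,m,R)$. By Fubini's theorem and preservation of measure, a.e. $a\in\Omega$ therefore has the following properties.

* The function $f_0(a)$ is a density with $H(f_0(a))<\infty$.
* The function $t\mapsto\langle|G|^2+J(f)+H(f)\rangle(t,X(t,a))$ is integrable on $(0,T)$.
* For a.e. $t$, both (19) and $\langle G\rangle=\nabla u$ hold at $(t,X(t,a))$.
* For a.e. $t$, (33) holds for all $(B,g_0,m,R)$.

Fix such an $a$. For the rest of this step, all averages and $\nabla u$ are evaluated at $(t,X(t,a))$. The parameters may now be chosen depending on $a$. Take $m\ge H(f_0(a))$.

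Let $R\to\infty$ in (33). Use monotone convergence on the left, (28) for the datum, and (11) and (32) for the integral. We find
$$\langle\mathcal Z\rangle(t)\le(1+N)\ell(0)\,h(f_0(a),g_0)+\int_0^t\langle\Sigma\rangle\,ds .$$
In particular, $\langle\mathcal Z\rangle$ is essentially bounded.

Write $W=(G-\nabla u)+(\nabla u-B)$. By (19), the identity $\langle G\rangle=\nabla u$, and (8),
$$\big\langle W:\tilde\tau+\nu_0|W|^2\big\rangle\le\nu_0|\nabla u-B|^2+C|\nabla u-B|\big(\langle J(f)\rangle+J(g)\big)^{1/2}=:\mathcal R(t).$$
Averaging (30) therefore gives
$$\langle\Sigma\rangle\le\mathcal R+C_4e^{-\ell}\langle J(f)\rangle-\ell'\langle\mathcal Z\rangle .$$
The Gronwall factor between times $s$ and $t$ is $e^{\ell(s)-\ell(t)}$. Since $\mathcal Z\ge h$ and $\ell(t)\ge m$, we obtain for a.e. $t$
$$\langle h(f,g(t))\rangle\le e^{\ell(0)}\Big[(1+N)\ell(0)\,h(f_0(a),g_0)+\int_0^T\mathcal R\,ds\Big]+C_4e^{-m}\int_0^T\langle J(f)\rangle\,ds.\tag{34}$$

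Apply (34) to the sequence $(B_j,g_{0,j})$ in the statement of the proposition. For fixed $m$, the numbers $N$ and $\ell(0)$ are bounded in $j$, by (17). The square bracket then tends to zero, again by (17). Hence
$$\limsup_{j\to\infty}\ \operatorname*{ess\,sup}_{t<T}\ \langle h(f,g_j(t))\rangle\le C_4e^{-m}\int_0^T\langle J(f)\rangle\,ds .$$
The left side does not depend on $m$. Letting $m\to\infty$ proves (22).

By (6) and the triangle inequality, for a.e. $t$ the measure $\pi=\pi_{t,X(t,a)}$ satisfies
$$\iint\|f-f'\|_{L^1(\mu)}\,d\pi(G,f)\,d\pi(G',f')\le2\big(2\langle h(f,g_j(t))\rangle\big)^{1/2}\to0 .$$
So its $f$-marginal is a Dirac mass. Then $\langle(G-\nabla u):\tau(f)\rangle=0$, and (19) forces $G=\nabla u$ $\pi$-almost surely. Since the flow preserves measure, $\pi_{t,x}$ is a Dirac mass for a.e. $(t,x)\in Q$. This proves Proposition 6. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

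By Proposition 6, $\pi_{t,x}$ is the Dirac mass at a point $(\nabla u(t,x),f(t,x))$. This defines $f$. Thus $\nabla u_n\to\nabla u$ and $\|f_n-f\|_*\to0$ in measure on $Q$. Both sequences are bounded in $L^2(Q)$, by (8) and (18), so they converge in $L^p(Q)$ for $p<2$. This gives all the stated convergences, and we may pass to the limit in (2).

We pass to the limit in (4) term by term.

* For bounded $\psi$, the functions $\int_Df_n\psi\,d\mu$ are bounded and converge in measure, hence in $L^2(Q)$. This handles the time derivative, the transport term and the drag term.
* The centre-of-mass term is bounded by $C\sqrt{\varepsilon_n}\,\big(\varepsilon_n\int_QI_x(f_n)\big)^{1/2}$, which tends to zero.
* In $L^2(dt\,dx\,d\mu)$ we have $\sqrt{f_n}\to\sqrt f$ strongly and $\nabla_q\sqrt{f_n}\rightharpoonup\nabla_q\sqrt f$ weakly. Therefore $\nabla_qf_n=2\sqrt{f_n}\,\nabla_q\sqrt{f_n}$ converges weakly in $L^1$ to $\nabla_qf$.

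The initial terms converge by assumption. The bound on $\mathcal E_0(u,f)$ follows from Fatou's lemma and weak lower semicontinuity. ∎

### Proof of Theorem 2

Take the solutions given by Theorem A with $\varepsilon=1/n$ on the time interval $(0,n)$. Apply Theorem 1 on $(0,T)$ for $T=1,2,\dots$ and extract a diagonal subsequence. ∎

### Proof of Theorem 3

(a) Fix $a$ as in Proposition 6, and put $f^a(t)=f(t,X(t,a))$ and $G^a(t)=\nabla u(t,X(t,a))$. By (22) and (6), $g_j\to f^a$ in $L^\infty(0,T;L^1(\mu))$. Using (17), we pass to the limit in (15) exactly as in the proof of Theorem 1. So $f^a$ solves (15) with $B=G^a$ and datum $f_0(a)$, and $\int_0^TI(f^a)\,dt<\infty$.

Viewed as a function independent of $x$, $f^a$ is a solution with drift $G^a$ in the sense of §3. Identity (13) therefore gives, for a.e. $t$,
$$H(f^a(t))+\int_0^tI(f^a)\,ds=H(f_0(a))+\int_0^tG^a:\tau(f^a)\,ds .$$
Integrating in $a$ proves (5).

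(b) In two dimensions, a weak Navier–Stokes solution with force in $L^2(0,T;H^{-1})$ satisfies the kinetic energy equality [10, Chapter III]. Here the force is $F+k\operatorname{div}\tau(f_n)$. Adding $k$ times (13) gives, for a.e. $t$,
$$\begin{aligned}&\int_\Omega\Big(\tfrac12|u_n(t)|^2+kH(f_n(t))\Big)+\int_0^t\!\!\int_\Omega\Big(\nu|\nabla u_n|^2+kI(f_n)+k\varepsilon_nI_x(f_n)\Big)\\&\qquad=\int_\Omega\Big(\tfrac12|u_{0,n}|^2+kH(f_{0,n})\Big)+\int_0^t(F,u_n)_{H^{-1},H_0^1}\,ds .\end{aligned}$$
Using (5) instead of (13), we get the same identity for $(u,f)$ without the $I_x$ term. This is the free-energy equality.

The right sides converge. Along a further subsequence and for a.e. $t$, each of the four terms on the left other than the $I_x$ term is lower semicontinuous. Hence each of these four terms converges, and the $I_x$ term tends to zero. Convergence of the norms, together with weak convergence, gives $\nabla u_n\to\nabla u$ in $L^2((0,t)\times\Omega)$.

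The limits do not depend on the further subsequence, and the conclusions for one $t$ imply those for all smaller $t$. They therefore hold for every $t<T$. ∎

## References

1. E. J. Balder, *Lectures on Young measure theory and its applications in economics*, Rend. Istit. Mat. Univ. Trieste 31 (2000), Suppl. 1, 1–69.
2. J. W. Barrett and E. Süli, *Existence and equilibration of global weak solutions to finitely extensible nonlinear bead-spring chain models for dilute polymers*, arXiv:1004.1432. Abridged version: Math. Models Methods Appl. Sci. 21 (2011), 1211–1289.
3. T. Dębiec and E. Süli, *On a class of generalised solutions to the kinetic Hookean dumbbell model for incompressible dilute polymeric fluids: existence and macroscopic closure*, Arch. Ration. Mech. Anal. 249 (2025), Paper 43; arXiv:2306.16901.
4. R. J. DiPerna and P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989), 511–547.
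5. M. I. Kadec and A. Pełczyński, *Bases, lacunary sequences and complemented subspaces in the spaces $L_p$*, Studia Math. 21 (1962), 161–176.
6. O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, *Linear and Quasilinear Equations of Parabolic Type*, Amer. Math. Soc., 1968.
7. P.-L. Lions and N. Masmoudi, *Global existence of weak solutions to some micro-macro models*, C. R. Math. Acad. Sci. Paris 345 (2007), 15–20.
8. N. Masmoudi, *Global existence of weak solutions to the FENE dumbbell model of polymeric flows*, Invent. Math. 191 (2013), 427–500; arXiv:1004.4015.
9. S. Peng, *Projection-lift equivalence and dissipation-tight compactness for continuum-state FENE-Markov fluids*, arXiv:2607.16993.
10. R. Temam, *Navier–Stokes Equations: Theory and Numerical Analysis*, 3rd ed., North-Holland, 1984.
11. V. I. Yudovich, *Non-stationary flows of an ideal incompressible fluid*, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032–1066.
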